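\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\bfF{{\mathbf F}}\def\bfl{{\mathbf l}}\def\bfp{{\mathbf p}}
\def\bfv{{\mathbf v}}\def\bfy{{\mathbf y}}\def\bfz{{\mathbf z}}
\def\bfalp{{\boldsymbol\alpha}}
\def\calA{{\mathcal A}}\def\calB{{\mathcal B}}\def\calE{{\mathcal E}}
\def\calF{{\mathcal F}}\def\calH{{\mathcal H}}\def\calS{{\mathcal S}}
\def\calT{{\mathcal T}}\def\calU{{\mathcal U}}\def\calZ{{\mathcal Z}}
\def\dbN{{\mathbb N}}\def\dbR{{\mathbb R}}\def\dbZ{{\mathbb Z}}
\def\eps{\varepsilon}\def\le{\leqslant}\def\ge{\geqslant}
\DeclareMathOperator{\card}{card}

\begin{document}
\title[Structured exceptional sets]{Davenport's method and structured
exceptional sets: the exponent $1/k$ for polynomial values}
\author{Claude}
\date{Autonomous unpublished manuscript}
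\begin{abstract}
We bound the number of values of a polynomial of degree $k$ lying in a Bohr
set or a convex progression. The bound has the optimal exponent $1/k$, whereas
Vinogradov's mean value theorem gives an exponent of order $1/k^2$. In
particular, we obtain optimal estimates for polynomial congruences in small
boxes, and show that $O(P^\eps\delta^{-k})$ summands suffice in Waring's problem
for an arbitrary set of density $\delta$ in $[1,P]$.
\end{abstract}
\maketitle

\section{Introduction}
Estimates for exceptional sets in Waring's problem depend on knowing how often
$k$th powers can meet a thin set of integers. Kawada and Wooley \cite{KW}
extract such information from a method of Davenport \cite{Dav}, and apply it to
the asymptotic formula when $k\le 8$. For larger degrees one turns to
Vinogradov's mean value theorem \cite{BDG,Woo}, whose consequences are quadratic
in $k$ where one expects them to be linear. The asymptotic formula requires
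$k^2-k+O(\sqrt k)$ variables, and Weyl's inequality has exponent $1/(k(k-1))$
(see \cite{Bou}). Likewise, the proportion of the values of a polynomial of
degree $k$ falling into a Bohr set of density $\delta$ is bounded only by about
$\delta^{2/(k(k+1))}$. Chow and Dietmann \cite{CD} have lately proved that
$G(k)\ll k$ (see also \cite{Dvd}), but their argument factorises the variables,
and applies neither to general polynomials nor to arbitrary sets of variables.
We remove the quadratic loss from the third of these problems, uniformly in the
rank of the Bohr set. We fall short of doing so in the first two, and claim no
new bound for the number of variables in the asymptotic formula.

Let $L$ be a discrete subgroup of $\dbR^d$, and let $\calB\subset\dbR^d$ be a
convex body symmetric about the origin. When $\bfF\in\dbR^d[x]$ has degree at
most $k$, and $\bfalp$ is its coefficient of $x^k$, we write
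\begin{align*}
N(P)&=\card\{x\in\dbZ:1\le x\le P,\ \bfF(x)\in L+\calB\},\\
W(P)&=\card\{n\in\dbZ:|n|\le P^k,\ n\bfalp\in L+\calB\}.
\end{align*}
Thus $W(P)$ is the size of a linear Bohr set. Here and below, $C$ denotes a
positive number depending at most on $k$ and $\eps$, and $P\ge2$. In \S\S2 and 3
we establish our principal conclusion.

\begin{theorem}\label{t1}
Let $k,d\in\dbN$. Then for each $\eps>0$, one has
$$N(P)\le C^dP^\eps W(P)^{1/k}.$$
\end{theorem}

The exponent $1/k$ is best possible, as one sees on taking $L=\dbZ$,
$\calB=[-\delta,\delta]$ and $\bfF(x)=(x/P)^k$. The lower order coefficients of
$\bfF$ play no part. Moreover, the dependence on $d$ is only exponential, so that
$d$ may be as large as a small multiple of $\log P$. The case $d=1$ already
gives a new estimate of Weyl type.

\begin{theorem}\label{t2}
Let $F\in\dbR[x]$ have degree $k$ and leading coefficient $\alpha$, and suppose
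that $|\alpha-a/q|\le q^{-2}$ with $(a,q)=1$. Then for $\delta>0$, one has
$$\card\{1\le x\le P:\|F(x)\|\le\delta\}\ll
P^{1+\eps}(\delta+q^{-1}+P^{-k}+\delta qP^{-k})^{1/k}.$$
In addition, when $H\ge1$, one has
$$\sum_{1\le h\le H}\Bigl|\sum_{1\le x\le P}e(hF(x))\Bigr|^2\ll
HP^{2+\eps}\Bigl(\frac1H+\frac1q+\frac1{P^k}+\frac q{HP^k}\Bigr)^{1/k}.$$
\end{theorem}

For large $k$, Weyl's inequality saves at most $P^{2/(k(k-1))}$ in each term of
the latter sum. Theorem \ref{t2} saves $H^{1/k}$ on average whenever
$H\le q\le P^k$.

Suppose next that $F\in\dbZ[x]$ has degree $k$ and leading coefficient coprime
to $m$. On applying the first estimate to a translate of $F/m$, one finds that
the congruence $y\equiv F(x)\pmod m$ has
\begin{equation}\label{1.1}
O\bigl(X^\eps(Y^{1/k}+X(Y/m)^{1/k})\bigr)
\end{equation}
solutions in any box with sides $X\ge2$ and $1\le Y\le m$. Both exponents are
sharp. When $Y=1$, bounds of this kind are due to Konyagin and Steger \cite{KS}
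and Coppersmith \cite{Cop}. When $X=Y$, the method of Cilleruelo, Garaev, Ostafe
and Shparlinski \cite{CGOS}, as developed by Kerr and Mohammadi \cite{KM}, has
$(Y/m)^{2/(k(k+1))}$ in place of $(Y/m)^{1/k}$.

We return now to Davenport's method. A {\it convex progression} of rank $d$ is a
set $z+g(\dbZ^d\cap\calB)$, where $z\in\dbZ$ and $g:\dbZ^d\to\dbZ$ is a
homomorphism. Every generalised arithmetic progression is contained in such a
set of comparable size.

\begin{theorem}\label{t3}
Let $\calZ$ be a convex progression of rank $d$ and cardinality $Z$. Then for
each $F\in\dbZ[x]$ of degree $k$, one has
$$\card\{1\le x\le P:F(x)\in\calZ\}\le C^dP^\eps Z^{1/k}.$$
In addition, when $k\ge2$ and $|\eta_n|\le1$, one has
$$\int_0^1\Bigl|\sum_{1\le x\le P}e(\alpha x^k)
\sum_{n\in\calZ}\eta_ne(n\alpha)\Bigr|^2d\alpha\le
C^dP^\eps Z\bigl(P+P^{1-\frac1{k-1}}Z^{\frac1{k-1}}\bigr).$$
\end{theorem}

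The case $j=1$ of Lemma 2.1 of \cite{KW} bounds the same integral by
$O(PZ+P^{1/2+\eps}Z^{3/2})$, for arbitrary sets $\calZ$. That estimate is trivial
once $Z>P^3$, whereas ours remains effective until $Z$ is nearly $P^k$.
Exceptional sets need not be convex progressions, and this is why Theorem
\ref{t3} does not bear directly on the asymptotic formula. Its hypothesis may,
however, be weakened.

\begin{theorem}\label{t4}
Suppose that $\calZ$ is a set of $Z$ integers with $\card(\calZ+\calZ)\le KZ$.
Then for each $F\in\dbZ[x]$ of degree $k$, one has
$$\card\{1\le x\le P:F(x)\in\calZ\}\le
\exp\bigl(C(\log2K)^4\bigr)P^\eps Z^{1/k}.$$
\end{theorem}

The first factor comes from Sanders' form of Freiman's theorem \cite{San}. Work
of Raghavan \cite{Rag} permits the exponent $4$ to be replaced by $1+\eps$, and
the polynomial Freiman--Ruzsa conjecture for convex progressions would replace
the whole factor by $(2K)^C$.

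Our last two conclusions, proved in \S5, require no structure at all.

\begin{theorem}\label{t5}
Let $\calA$ be any set of $A\ge1$ integers in $[1,P]$, and let $F\in\dbZ[x]$ have
degree $k$. Then whenever $s\ge C\log P$, one has
$$\int_0^1\Bigl|\sum_{x\in\calA}e(\alpha F(x))\Bigr|^{2s}d\alpha\ll
P^\eps A^{2s-k}.$$
\end{theorem}

The example $F(x)=x^k$, $\calA=[1,A]\cap\dbZ$ shows that the exponent of $A$ is
sharp. When $F(x)=x^k$, the weighted form of Vinogradov's mean value theorem
\cite{Woo} requires only $s\ge k(k+1)/2$, but it gives the bound
$A^{2s}P^{\eps-k}(P/A)^{k(k+1)/2}$. This is trivial unless $A>P^{1-2/(k+1)}$.
Theorem \ref{t5} replaces the last factor by $(P/A)^k$.

\begin{theorem}\label{t6}
Let $\calA$ be a set of $A$ positive integers, with greatest common divisor $1$
and largest element $P$. Then there is an integer $s\ll P^\eps(P/A)^k$ such that
every integer $n\ge sP^k$ is the sum of at most $s+nP^{-k}$ $k$th powers of
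elements of $\calA$.
\end{theorem}

The same deduction from Vinogradov's mean value theorem gives the exponent
$k(k+1)/2$. The exponent $k$ is again optimal, for when
$\calA=\{1,q,2q,\dots,(A-1)q\}$, the integers $n\equiv-1\pmod{q^k}$ force
$s\ge q^k-2$.

Some of our tools have well-known antecedents. Lemma \ref{l1} is a transference
estimate in the spirit of Banaszczyk \cite{Ban}, proved with a test function of
the type used by Cohn and Elkies \cite{CE}. Lemma \ref{l2} is a dual form, in
growing dimension, of the methods of Bombieri and Pila \cite{BP} and Coppersmith
\cite{Cop}. Lemma \ref{l4} is an arithmetic substitute for the Wronskian argument
of Guruswami and Kopparty \cite{GK}, and \S5 begins with a device of Hal\'asz
\cite{Hal}.

As usual, we write $e(z)=e^{2\pi iz}$, and $\|z\|$ is the distance from $z$ to the
nearest integer. Implicit constants depend at most on $k$ and $\eps$, and the
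values of $C$ and $\eps$ may change between occurrences. The letter $\eta$
denotes a positive number at most $1$, eventually chosen in terms of $\eps$, on
which constants may also depend. We repeatedly use the fact that $t\calB$ is
covered by at most $(2t+1)^d$ translates of $\calB$.

\section{Lattice points near a polynomial curve}
In this section we prove Theorem \ref{t1} with the exponent $1$ in place of
$1/k$. We first show that when a lattice has no short vectors, the short vectors
of its dual lattice $\Lambda^*$ cannot lie on a cone of small degree.

\begin{lemma}\label{l1}
Let $\Lambda$ be a lattice of full rank in $\dbR^n$ having no non-zero vector of
length less than $\lambda$. Let $T$ be a non-zero real homogeneous polynomial of
degree $J\ge0$. Then there exists $\xi\in\Lambda^*$ with
$|\xi|\le(n+2J)/\lambda$ and $T(\xi)\ne0$.
\end{lemma}

\begin{proof}
We may suppose that $\lambda=1$. Put $m=n+2J$. On $\dbR^m$, the function
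$\psi(x)=\max\{0,\frac14-|x|^2\}$ satisfies
$\int|\nabla\psi|^2=2m(m+4)\int\psi^2$. By approximation, there is therefore a
smooth real radial function $\psi$, with compact support in $|x|<\frac12$, such
that $\int|\nabla\psi|^2<4\pi^2m^2\int\psi^2$. Write
$\widehat\psi(\xi)=\phi(|\xi|)$. Then $\phi$ is real, and Plancherel's theorem
gives
\begin{equation}\label{2.1}
\int_0^\infty(r^2-m^2)\phi(r)^2r^{m-1}\,dr<0.
\end{equation}
On $\dbR^n$, the function $\phi(|\xi|)$ is the Fourier transform of the function
obtained from $\psi$ by integrating out $2J$ variables. Hence
$$\Phi(\xi)=(|\xi|^2-m^2)T(\xi)^2\phi(|\xi|)^2$$
is a Schwartz function on $\dbR^n$ whose Fourier transform is supported in the
open unit ball. By Poisson summation, the sum of $\Phi$ over $\Lambda^*$ is a
positive multiple of $\int\Phi$. In polar coordinates, this integral is a
positive multiple of that in (\ref{2.1}). Thus $\Phi(\xi)<0$ for some
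$\xi\in\Lambda^*$, and the lemma follows.
\end{proof}

\begin{lemma}\label{l2}
Put $\lambda=15\cdot2^{k/\eta}$. Let $\Lambda$ be a discrete subgroup of $\dbR^n$
having no non-zero vector of length less than $\lambda$, and let
$\bfp\in\dbR^n[u]$ have degree less than $k$. Let $\calU$ be a set of integers in
$[1,P]$, and suppose that $\bfy:\calU\to\Lambda$ satisfies
$|\bfy(u)-\bfp(u)|\le2$. Suppose also that on $\calU$, the function $u^k$ is an
affine function of $\bfy(u)$. Then $\card\calU\le C^nP^{2\eta}$.
\end{lemma}

\begin{proof}
Let $V$ be the real span of $\Lambda$, and let $\Lambda^*$ be the dual lattice in
$V$. We may suppose that $V\ne0$, since otherwise $\card\calU\le1$. Assign weight
$1$ to $u$ and weight $k$ to each coordinate of $\bfy$. Denote by $\calF_w$ the
space of functions on $\calU$ given by real polynomials in $u$ and $\bfy(u)$ of
weight at most $w$, with $\calF_{-1}=0$. Write $w=kJ+i$ with $0\le i<k$. Our last
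hypothesis shows that $\calF_w$ is spanned by $\calF_{w-1}$ together with the
functions $u^i(\xi\cdot\bfy)^J$ $(\xi\in V)$. Since $\bfp$ has degree less than
$k$, we also have
\begin{equation}\label{2.2}
\frac{u^i(\xi\cdot(\bfy-\bfp))^J}{J!}\equiv\frac{u^i(\xi\cdot\bfy)^J}{J!}
\equiv u^i\binom{\xi\cdot\bfy}{J}\pmod{\calF_{w-1}}.
\end{equation}

Call two subsets of $\calU$ {\it $w$-equivalent} when every function in $\calF_w$
has the same sum over both. When $w=-1$ there is one equivalence class. When $w$
is large, the space $\calF_w$ contains all functions on $\calU$, and there are
$2^{\card\calU}$ classes. We bound the extent to which a class can split on
passing from $w-1$ to $w$.

To each $\calS\subseteq\calU$ we attach the homogeneous polynomial
$$T_\calS(\xi)=\frac1{J!}\sum_{u\in\calS}
u^i\bigl(\xi\cdot(\bfy(u)-\bfp(u))\bigr)^J\qquad(\xi\in V).$$
Suppose that $\calS$ and $\calS'$ are $(w-1)$-equivalent. By (\ref{2.2}), they
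are $w$-equivalent precisely when $T_\calS=T_{\calS'}$, and in any case
$T_\calS-T_{\calS'}$ takes integral values on $\Lambda^*$. Equip the homogeneous
polynomials of degree $J$ on $V$ with the norm
$$|T|_J=\max\{|T(\xi)|:\xi\in V,\ |\xi|\le(n+2J)/\lambda\}.$$
It follows from Lemma \ref{l1} that $|T_\calS-T_{\calS'}|_J\ge1$ unless
$T_\calS=T_{\calS'}$. On the other hand, with $B=e^nP^k$, we have
$$|T_\calS|_J\le P^k\Bigl(\frac2\lambda\Bigr)^J\frac{(n+2J)^J}{J!}
\le P^ke^{n+2J}\Bigl(\frac2\lambda\Bigr)^J\le2^{-Jk/\eta}B.$$
Let $J_0$ be the largest integer with $2^{J_0}\le(2B)^{\eta/k}$. Then no class
splits when $J>J_0$. When $J\le J_0$, a volume comparison shows that each class
splits into at most $(2B+1)^{D_J}$ classes, where $D_J=\binom{n+J-1}{J}$. Since
$\sum_{J\le J_0}D_J\le2^{n+J_0}$, we conclude that
$$\card\calU\le k2^n(2B)^{\eta/k}\log_2(2B+1)\le C^nP^{2\eta}.\qedhere$$
\end{proof}

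Short vectors may be removed by passing to a sublattice. In order to treat a
general convex body, we recall a theorem of Milman \cite{Mil} (see also Chapter 7
of \cite{Pis}). There is an absolute constant $C_0$ such that, for each $\calB$,
there exists an ellipsoid $\calE$ centred at the origin for which each of $\calB$
and $\calE$ is covered by at most $C_0^d$ translates of the other.

\begin{lemma}\label{l3}
One has $N(P)\le C^dP^\eps W(P)$.
\end{lemma}

\begin{proof}
After a linear change of variables, we may suppose that $\calE$ is the unit ball.
Take $\lambda$ as in Lemma \ref{l2}, put $\mu=\card(L\cap\calB)$, and consider the
discrete group
$$\Lambda_0=\{(mP^{-k},m\bfalp-\bfl):m\in\dbZ,\ \bfl\in L\}\subset\dbR^{1+d}.$$
Call a vector {\it short} when its length is less than $\lambda$, and let $\nu$ be
the number of short vectors in $\Lambda_0$, including zero. The ball of radius
$\lambda$ is covered by $C^d$ translates of
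$[-\frac12,\frac12]\times\frac14\calB$. Two points in the same translate differ
by an element of $[-1,1]\times\frac12\calB$. This set contains at most
$\mu W(P)$ points of $\Lambda_0$, since there are at most $W(P)$ choices for $m$,
and then at most $\mu$ for $\bfl$. Hence $\nu\le C^d\mu W(P)$.

Choose a prime $p$ with $\nu<p\le2\nu$. No non-zero short vector lies in
$p\Lambda_0$, for otherwise there would be more than $p$ short vectors. A random
homomorphism $\Lambda_0\to\dbZ/p\dbZ$ therefore annihilates each non-zero short
vector with probability $1/p$, and so some homomorphism annihilates none. Its
kernel $\Lambda$ has index at most $p$, and has no non-zero short vector.

There are at least $\mu N(P)$ pairs $(u,\bfl)\in\dbZ\times L$ with $1\le u\le P$
and $\bfF(u)-\bfl\in2\calB$. We may thus select at least $\mu N(P)/(C^dp)$ of them
for which $\bfF(u)-\bfl$ lies in a fixed translate $\bfz+\calE$, and
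$(u^kP^{-k},u^k\bfalp-\bfl)$ lies in a fixed coset $\bfv+\Lambda$. Two selected
pairs with the same $u$ give a vector of $\Lambda$ of length at most $2$, and
hence coincide. Define
$$\bfy(u)=(u^kP^{-k},u^k\bfalp-\bfl)-\bfv,\qquad
\bfp(u)=(0,u^k\bfalp-\bfF(u)+\bfz)-\bfv.$$
Then $\bfp$ has degree less than $k$, and
$\bfy(u)-\bfp(u)=(u^kP^{-k},\bfF(u)-\bfl-\bfz)$ has length at most $\sqrt2$. Lemma
\ref{l2} now gives $\mu N(P)\le C^dpP^{2\eta}$, and the conclusion follows from
the bound $p\le C^d\mu W(P)$.
\end{proof}

\section{The choice of a modulus}
We intend to apply Lemma \ref{l3} within residue classes to a modulus $q$, which
replaces $\bfalp$ by $q^k\bfalp$. We therefore seek $q$ not much larger than
$W(P)^{1/k}$ for which the resulting linear Bohr set is almost trivial. Write
$$G(c)=\{n\in\dbZ:n\bfalp\in L+c\calB\},\qquad
w_q(M,c)=\card\{m\in\dbZ:|m|\le M,\ q^km\in G(c)\}.$$
The sets $G(c)$ are symmetric, and $G(c)+G(c')\subseteq G(c+c')$. Cover
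$[-cM,cM]$ by intervals of length $M$, cover $c\calB$ by translates of
$\frac12\calB$, and take differences within each piece. In this way one finds
that
\begin{equation}\label{3.1}
w_q(cM,c)\le(2c+1)(4c+1)^dw_q(M,1)\qquad(c\ge1).
\end{equation}

\begin{lemma}\label{l4}
There is a natural number $q\le C^dP^{3\eta}W(P)^{1/k}$ for which
$w_q((P/q)^k,1)\le P^\eta$.
\end{lemma}

\begin{proof}
Any $q>P$ satisfies the second condition, so we may suppose that $P$ is large in
terms of $k$ and $\eta$. Put
$$R=\lceil k^2/\eta\rceil+k+1,\quad T=\lceil(k+R)/\eta\rceil,\quad
Q=\lceil C_1^dP^{3\eta}W(P)^{1/k}\rceil,$$
where $C_1=C_1(k,\eta)$ is sufficiently large. No other constant below depends on
$C_1$. Suppose, if possible, that $w_q((P/q)^k,1)>P^\eta$ for every $q$ with
$Q<q\le(2T+2)Q$. Each such $q$ is then at most $P$. Let $M_q$ be the least natural
number with $w_q(M_q,1)>P^\eta$, so that
\begin{equation}\label{3.2}
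M_q\le(P/Q)^k\quad\text{and}\quad w_q(M_q,1)\le3P^\eta.
\end{equation}

Fix for the moment coprime integers $a$ and $v$ with $Q<a\le2Q$ and
$1\le v\le Q$, and put $q_t=a+tv$. Divide $\{1,\dots,2T\}$ into sets $\calT_1$ and
$\calT_2$ of cardinality $T$, and choose $M$, in such a way that
$$\max_{t\in\calT_1}M_{q_t}=M\le\min_{t\in\calT_2}M_{q_t}.$$

Our first step is to construct a polynomial divisible by $(a+tv)^k$ whose
coefficients lie in $G(O(1))$. Choose distinct $t_1,\dots,t_R\in\calT_1$, and let
$\ell_1,\dots,\ell_R$ be the associated Lagrange interpolation polynomials. With
$\Delta=(2T)!$, each $\Delta\ell_i$ has integral coefficients of size $O(1)$.
There are more than $P^{\eta R}$ tuples $(m_1,\dots,m_R)$ with $|m_i|\le M$ and
$q_{t_i}^km_i\in G(1)$. The coefficients of $t^{R-k},\dots,t^{R-1}$ in
$\sum_im_i\Delta\ell_i(t)$ take only $O(M^k)=O(P^{k^2})$ sets of values, and hence
agree for two distinct tuples. By subtraction, we obtain a non-zero polynomial
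$m\in\dbZ[t]$, of degree less than $R-k$ and with coefficients $O(M)$, such that
$q_{t_i}^km(t_i)=\Delta z_i$ with $z_i\in G(2)$. The polynomial
$$n(t)=(a+tv)^km(t)$$
has degree less than $R$, and so is equal to $\sum_iz_i\Delta\ell_i(t)$. By
(\ref{3.2}), moreover, we have $z_i\ll Q^kM\le P^k$. It follows that for
$1\le t\le2T$, all coefficients of $n(t+s)$, regarded as a polynomial in $s$, lie
in
\begin{equation}\label{3.3}
G(c)\cap[-cP^k,cP^k],
\end{equation}
for a suitable $c=c(k,\eta)\ge1$.

Next we choose a convenient value of $t$. By Gauss' lemma, we may write
$n(t)=(a+tv)^jb(t)$, where $k\le j<R$, $b\in\dbZ[t]$ and $b(-a/v)\ne0$. Since $b$
divides $m$ in $\dbZ[t]$, its coefficients are $O(M)$. The non-zero integer
$\rho=v^{\deg b}b(-a/v)$ is therefore $O(P^{k+R})$. One has
$\rho\equiv v^{\deg b}b(t)\pmod{q_t}$, so that $(q_t,b(t))$ divides $\rho$. Also,
$(q_t,q_{t'})$ divides $t-t'$. Thus
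$$\prod_{t\in\calT_2}(q_t,b(t))\ll|\rho|\ll P^{k+R},$$
and there exists $t\in\calT_2$ with $(q_t,b(t))\ll P^\eta$. Put $q=q_t$ and
$b_0=b(t)$. We have $|m(t)|\ll M\le M_q$ and $q^km(t)\in G(c)$. Hence, by
(\ref{3.1}) and (\ref{3.2}), once $q$ is given there are at most $C^dP^\eta$
possibilities for $m(t)=q^{j-k}b_0$.

We now allow $a$ and $v$ to vary. There are $\gg Q^2$ admissible pairs $(a,v)$,
and at most $C^dQP^\eta$ possibilities for $(t,j,q,b_0)$. Some one quadruple
therefore arises from at least $C^{-d}QP^{-\eta}$ pairs. These pairs have
distinct values of $v$, because $a=q-tv$, and each such $v$ satisfies $v<q$ and
$(v,q)=1$. For $1\le i\le k$, let $n_i(v)$ be the coefficient of $s^i$ in the
corresponding polynomial $n(t+s)=(q+sv)^jb(t+s)$. Then $n_i(v)$ lies in the set
(\ref{3.3}), and
$$n_i(v)\equiv\binom jiq^{j-i}v^ib_0\pmod{q^{j-i+1}}.$$
The greatest common divisor of $\binom jib_0$ and $q$ is $O(P^\eta)$. Also, a
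reduced residue modulo a divisor of $q$ has at most $2k^{\omega(q)}\ll P^\eta$
$i$th roots. Consequently, each residue class modulo $q$ contains
$n_i(v)/q^{j-i}$ for at most $O(P^{2\eta})$ values of $v$. For each $i$, we may
thus choose at least $C^{-d}QP^{-3\eta}$ of the integers $n_i(v)$ which are
distinct modulo $q^{j-i+1}$.

The sums $n_1+\dots+n_k$ formed from these choices are distinct. Indeed,
reduction modulo $q^{j-k+1}$ determines $n_k$, then reduction modulo $q^{j-k+2}$
determines $n_{k-1}$, and so on. We deduce from (\ref{3.1}) that
$$(C^{-d}QP^{-3\eta})^k\le w_1(kcP^k,kc)\le C^dW(P).$$
This contradicts the definition of $Q$ when $C_1$ is large enough, and so the
lemma is established.
\end{proof}

Take $q$ as in Lemma \ref{l4}. If $q\ge P$, then $N(P)\le q$, and there is nothing
more to prove. Otherwise, write each integer in $[1,P]$ as $x_0+qu$, with
$-q<x_0\le0$ and $1\le u\le2P/q$. The coefficient of $u^k$ in $\bfF(x_0+qu)$ is
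$q^k\bfalp$. Lemma \ref{l3} and (\ref{3.1}) therefore yield
$$N(P)\le qC^dP^\eta w_q((2P/q)^k,1)\le C^dP^{5\eta}W(P)^{1/k}.$$
On taking $\eta$ small in terms of $\eps$, we obtain Theorem \ref{t1}.

\section{Fractional parts and structured sets}
We begin with Theorem \ref{t2}. Take $L=\dbZ$ and $\calB=[-\delta,\delta]$. Any
$\lceil q/2\rceil$ consecutive multiples of $\alpha$ are spaced at least $1/(2q)$
apart modulo $1$, whence $W(P)\ll(1+P^k/q)(1+q\delta)$. The first estimate of the
theorem now follows from Theorem \ref{t1}.

For the second, let $\phi(t)=(\sin\pi t)^2/(\pi t)^2$. Poisson summation shows
that $\sum_{h\in\dbZ}\phi(h/(2H))e(h\theta)$ is $O(H)$, and vanishes unless
$\|\theta\|\le1/H$. Since $\phi$ is non-negative, and $\phi(t)\gg1$ for
$|t|\le\frac12$, the sum in question is
$$\ll H\card\{1\le x,y\le P:\|F(x)-F(y)\|\le1/H\}.$$
It remains only to apply the first estimate for each fixed $y$.

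We turn to Theorem \ref{t3}. Put $\calZ_0=g(\dbZ^d\cap\calB)$, and let
$F\in\dbZ[x]$ have degree $k$ and leading coefficient $a$. We claim that
\begin{equation}\label{4.1}
\card\{1\le x\le P:F(x)\in\calZ_0\}\le
C^dP^\eps\bigl(\card\{|n|\le P^k:an\in\calZ_0\}\bigr)^{1/k}.
\end{equation}
This is trivial when $g=0$. Otherwise, write $g(\dbZ^d)=b\dbZ$ with $b\in\dbN$,
and choose $\bfv\in\dbZ^d$ with $g(\bfv)=b$. In $\dbR^{d+1}$, put
$$L'=(\ker g)\times\dbZ,\qquad
\calB'=\calB\times[-\tfrac1{2b},\tfrac1{2b}].$$
An integer $n$ satisfies $(n/b)(\bfv,1)\in L'+\calB'$ if and only if
$n\in\calZ_0$. Indeed, the last coordinate forces $b\mid n$, and the points of
$\dbZ^d$ mapped to $n$ are then those of $(n/b)\bfv+\ker g$. Thus (\ref{4.1}) is
the case $\bfF(x)=b^{-1}F(x)(\bfv,1)$ of Theorem \ref{t1}. On applying it to
$F-z$, we obtain the first estimate of Theorem \ref{t3}.

Next put $\calZ'=g(\dbZ^d\cap2\calB)$. This set contains $\calZ-\calZ$, and a
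covering of $2\calB$ by translates of $\frac12\calB$ shows that
$\card\calZ'\le9^dZ$. By orthogonality, the integral in Theorem \ref{t3} is at
most $Z$ times the number of pairs $1\le x,y\le P$ with $x^k-y^k\in\calZ'$. At
most $P$ of these have $x=y$. When $h\ne0$, the polynomial $(y+h)^k-y^k$ has
degree $k-1$ and leading coefficient $kh$. By (\ref{4.1}), the number of pairs
with $x-y=h$ is therefore at most $C^dP^\eps W_h^{1/(k-1)}$, where
$$W_h=\card\{|n|\le P^{k-1}:khn\in\calZ'\}.$$
The divisor bound gives $\sum_{0<|h|<P}W_h\ll P+9^dP^\eps Z$. It follows from
H\"older's inequality that
$$\sum_{0<|h|<P}W_h^{1/(k-1)}\le
C^dP^\eps\bigl(P+P^{1-\frac1{k-1}}Z^{\frac1{k-1}}\bigr),$$
and the proof of Theorem \ref{t3} is complete.

Finally, suppose that $\card(\calZ+\calZ)\le KZ$. Sanders \cite{San} shows that,
for some $D\ll(\log2K)^4$, the set $\calZ$ is covered by at most $e^D$ translates
of a convex progression of rank at most $D$ and cardinality at most $e^DZ$.
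Theorem \ref{t4} follows on applying Theorem \ref{t3} to each translate.

\section{Waring's problem for arbitrary sets}
We prove Theorem \ref{t5} by using the largest values of the exponential sum to
build a Bohr set, of rank about $\eps\log P$, which contains many values of a
translate of $F$. Let $C_2\ge2$ be an admissible constant in Theorem \ref{t1}, and
put
$$d=\lceil\eps\log P/\log C_2\rceil,\qquad H=\lceil36C_2^{2k/\eps}\rceil.$$
Then $C_2^d\ll P^\eps$ and $(36/H)^{d/2}\le P^{-k}$. Write
$$f(\alpha)=\sum_{x\in\calA}e(\alpha F(x)),\qquad
\Theta(\alpha)=A^{-2}\sum_{x,y\in\calA}\|\alpha(F(x)-F(y))\|^2.$$
Let $\Gamma$ be the set of $\alpha\in[0,1)$ with $\Theta(\alpha)\le(4H)^{-2}$, and
let $\gamma>0$ be its measure. Since $\cos2\pi\theta\le1-8\|\theta\|^2$, we have
$|f(\alpha)|^2\le A^2e^{-8\Theta(\alpha)}$. Hence, when $s\ge2kH^2\log P$, one has
\begin{equation}\label{5.1}
\int_0^1|f(\alpha)|^{2s}\,d\alpha\le A^{2s}(\gamma+P^{-k}).
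\end{equation}

Let $\calB$ be the ball $|\bfz|^2\le d/(8H^2)$ in $\dbR^d$, and consider any
$\bfalp\in\Gamma^d$. By Markov's inequality, at least half of the pairs
$(x,y)\in\calA^2$ satisfy $(F(x)-F(y))\bfalp\in\dbZ^d+\calB$. Fixing a suitable
$y$, and writing $a$ for the leading coefficient of $F$, we infer from Theorem
\ref{t1} that
\begin{equation}\label{5.2}
A\ll P^{2\eps}W_\bfalp^{1/k},\quad\text{where}\quad
W_\bfalp=\card\{|n|\le P^k:an\bfalp\in\dbZ^d+\calB\}.
\end{equation}

We choose $\alpha_1,\dots,\alpha_d$ independently and uniformly from $\Gamma$. Put
$\mu(m)=\gamma^{-1}\int_\Gamma e(m\alpha)\,d\alpha$, so that
$\sum_m|\mu(m)|^2=\gamma^{-1}$. Apart from at most $H^3/\gamma$ integers $n$, one
then has $|\mu(han)|\le1/H$ for $1\le h<H$. Consider an integer $n$ with this
property. When $\|\theta\|\le1/(2H)$, one has
$|H^{-1}\sum_{h=1}^He(h\theta)|^2\ge\frac13$. The probability that
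$\|an\alpha_i\|\le1/(2H)$ is therefore at most
$$3H^{-1}\sum_{|h|<H}|\mu(han)|\le9/H.$$
But if $an\bfalp\in\dbZ^d+\calB$, then $\|an\alpha_i\|\le1/(2H)$ for at least half
of the indices $i$. This occurs with probability at most
$2^d(9/H)^{d/2}\le P^{-k}$. The expectation of $W_\bfalp$ is consequently at most
$H^3/\gamma+3$, and so $W_\bfalp\ll1/\gamma$ for some $\bfalp\in\Gamma^d$. It now
follows from (\ref{5.2}) that $\gamma\ll P^{2k\eps}A^{-k}$, and on substituting
into (\ref{5.1}) we arrive at Theorem \ref{t5}.

In order to deduce Theorem \ref{t6}, put $s_0=\lceil C\log P\rceil$. By Theorem
\ref{t5} and Cauchy's inequality, the sums of $s_0$ $k$th powers of elements of
$\calA$ take $\gg P^{-\eps}A^k$ distinct values, all lying in $[1,s_0P^k]$. Let
$\calS$ be the set of residues modulo $P^k$ of sums of at most $s_0$ such powers,
the empty sum included. Then $\card\calS\gg P^{-\eps}A^k$. Moreover, the set
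$\calS$ contains $0$, and our hypothesis on the greatest common divisor ensures
that it generates $\dbZ/P^k\dbZ$.

Put $h=\lceil2P^k/\card\calS\rceil$. If the $h$-fold sumset $h\calS$ were not the
whole group, then its stabiliser $\calH$ would be a proper subgroup, and $\calS$
would meet at least two of its cosets. Kneser's theorem (see Theorem 5.5 of
\cite{TV}) would then give the impossible inequality
$$\card(h\calS)\ge h\card(\calS+\calH)-(h-1)\card\calH
>\tfrac12h\card\calS\ge P^k.$$
Thus, with $s=hs_0\ll P^\eps(P/A)^k$, every integer $n\ge sP^k$ is congruent
modulo $P^k$ to a sum of at most $s$ $k$th powers of elements of $\calA$. This sum
does not exceed $n$, and the difference is a sum of at most $nP^{-k}$ copies of
$P^k$. Since $P\in\calA$, this establishes Theorem \ref{t6}.

\end{document}
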